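\documentclass[a4paper]{amsart}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Quasi-isometric classification of the groups $nV$]{The quasi-isometric classification of the higher dimensional Thompson groups $nV$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Brin--Thompson groups $nV$ and $mV$ are quasi-isometric only when $n=m$.
The invariant is the cost of filling integral cycles by real chains:
for $n \geq 2$, this cost is polynomial in every dimension below $n$ and superpolynomial in dimension $n$.
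We also show that the Dehn function of $2V$ is at least exponential.
\end{abstract}
\maketitle

\section{Introduction}

An element of Thompson's group $V$ does very little to an infinite binary string:
it reads a few symbols from the front and writes others in their place.
In other words, it operates a stack.
If we allow $n$ stacks, we obtain Brin's group $nV$ \cite{Brin}.
Can the number of stacks be seen in the geometry of the group?
With two stacks, a long message can be poured from one into the other, uncovering first what lies beneath it on one side and then what lies beneath it on the other.
However, the two sides cannot be uncovered together, because the message has to be kept somewhere.
With $n$ stacks, any $n-1$ can be uncovered together, but not all $n$.
We shall see that this creates cycles in $nV$ that are very hard to fill, and that there are no such cycles in any lower dimension.

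The groups $nV$ are the basic examples in the work of Lawson, Sims and Vdovina \cite{LSV},
who attach a group $\mathscr{G}(C)$ to each suitable higher rank graph $C$ and look for invariants that tell these groups apart.
The group $nV$ comes from a graph of rank $n$, namely a product of $n$ free monoids.
Bleak and Lanoue \cite{BL} proved that the groups $nV$ are pairwise non-isomorphic,
and Matte Bon \cite{MB} proved that $nV$ does not embed in $mV$ when $n>m$.
These results, like the invariants of \cite{LSV}, depend on recovering the action on the Cantor space from the multiplication in the group,
and so they do not apply to quasi-isometries.
To our knowledge, no two of the groups $nV$ have previously been distinguished up to quasi-isometry.
As for filling functions, Weis \cite{Weis} has shown that those of $V$ are polynomially bounded in all dimensions.
The Dehn functions of $nV$, for $n \geq 2$, are recorded as unknown in \cite{Zaremsky};
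Birget \cite{Birget2020} showed that a polynomial bound would imply $\mathsf{NP}=\mathsf{coNP}$.

Our main results are Theorems~\ref{them:upper}, \ref{them:lower} and \ref{them:main}.
Together, they say the following; the precise definition of polynomial fillings is in Section~2.2.

\vspace{3mm}
\begin{center}
\fbox{\begin{minipage}{26em}
Let $n \geq 2$. The group $nV$ has polynomial fillings in each dimension $d$ with $2 \leq d \leq n-1$, but not in dimension $n$.
For all $n,m \geq 1$, the groups $nV$ and $mV$ are quasi-isometric if and only if $n=m$.
\end{minipage}}
\end{center}
\vspace{3mm}

Thus the rank plays the same part here as it does for non-uniform lattices in the theorem of Leuzinger and Young \cite{LY}.

Most of the work goes into the upper bound.
After fixing conventions in Section~2, we show in Section~3 that word length in $nV$ may be replaced by circuit size.
In Section~4, we enlarge the group to a complex in which the stacks are supplemented by an unordered pool of bits.
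Section~5 shows that the pool can be emptied into the stacks at polynomial cost in dimensions up to $n-1$;
this is the only source of the restriction on the dimension.
The pool is then used twice.
In Section~6, it allows us to define an idempotent product, which forces an auxiliary complex to have polynomial fillings.
In Section~7, it allows us to fill $2^{k}$ copies of a cycle for little more than the price of one.
Finally, in Section~8, we exhibit the hard cycles.
The bound on the Dehn function of $2V$, Corollary~\ref{cor:dehn}, needs only Lemma~\ref{lem:winding} and can be read at once.

\begin{remark}{\em Several of our tools are quantitative forms of older ideas.
Section~3 rests on Bennett's reversible computation \cite{Bennett}, which Birget brought to the Thompson groups \cite{Birget2008,Birget2020}.
Our plain frames are essentially the vertices of the Stein complex used in \cite{FMWZ}, and the posets of Section~5.1 are finite versions of Brown's posets for the Houghton groups \cite{Brown}.
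The argument of Section~6 is modelled on Eckmann's study of spaces with means \cite{Eckmann}.
Lemma~\ref{lem:fibre} is in the spirit of the stability arguments of \cite{SW,Li},
and dividing by a large multiplicity to shrink a real chain is familiar from \cite{Gromov}.
A general framework for homological algebra with polynomial bounds is given in \cite{SauerWeis}.}
\end{remark}

\begin{center}
{\bf Some notation}
\end{center}

\begin{itemize}
\item $X$ the product of $n$ binary Cantor spaces, and $G=nV$. Section~2.1.
\item $\lambda_{w}$ the map that writes $w$ on top of the stacks. Section~2.1.
\item $\cF$ the set of frames, and $\cU$ the set of charts that cover $U=\lambda_{1}X$ and omit the point $o$.
A superscript $0$ means that all pools are empty. Section~4.1.
\item $\|c\|$ and $\|c\|_{a}$ the mass and the weighted mass of a chain. Sections~2.2 and~4.1.
\item $\beta$, $\gamma$ and $\pi$ the chain maps that make simplices thin, empty the pools, and return to the group. Sections~4.2, 5.2 and 5.3.
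\item $\mu$ the product of charts. Section~6.1.
\end{itemize}

\section{Background definitions}

\subsection{The groups $nV$}

Put $X=(\{0,1\}^{\mathbb{N}})^{n}$.
We call the $n$ components of a point its {\em stacks} and their entries {\em cells}; a stack begins at its {\em top}.
Let $C$ be the product of $n$ copies of the free monoid $\{0,1\}^{\ast}$.
For $w \in C$, put $\lambda_{w}(x)=wx$.
When $w$ is a single binary word, as in $\lambda_{0}$ or $\lambda_{01}$, it is written on the first stack.
The sets $\lambda_{w}X$ are {\em cylinders}, of {\em depth} $L$ if each component of $w$ has length $L$.

A {\em dyadic map} is a bijection between clopen subsets of $X$ that is a finite union of maps $\lambda_{v}\lambda_{w}^{-1}$.
The dyadic maps form the Boolean inverse monoid $\mathsf{B}(C)$ of \cite{LSV}, and $G=nV$ is its group of units.
This group is finitely presented, indeed of type $F_{\infty}$ \cite{FMWZ}, and we give it a left-invariant word metric.
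It contains the simple group $V=1V$ \cite{CFP}, acting on the first stack.

A {\em brick} is a dyadic map with domain $X$; the bricks $\lambda_{w}$ are {\em standard}.
If $b$ and $b'$ are bricks with disjoint images, their {\em merge} is the brick $b \ast b'$ with $(b \ast b')\lambda_{0}=b$ and $(b \ast b')\lambda_{1}=b'$.

\subsection{Chains and fillings}

A {\em $p$-simplex} of a set $S$ is a $(p+1)$-tuple of elements of $S$.
A {\em chain} is a finite real linear combination of simplices, where a simplex with two equal consecutive vertices counts as zero.
Its {\em mass} $\|c\|$ is the sum of the absolute values of its coefficients.
A $0$-cycle is required to have coefficient sum zero.
Two maps $f,f' \colon S \rightarrow S'$ are chain homotopic through the {\em prism}
$$(x_{0},\ldots,x_{p}) \mapsto \sum_{i} (-1)^{i}(fx_{0},\ldots,fx_{i},f'x_{i},\ldots,f'x_{p}).$$
In a metric space, a chain has {\em scale} at most $s$ if its simplices have diameter at most $s$.\\

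\noindent
{\bf Definition. }Let $d \geq 2$.
A finitely generated group has {\em polynomial fillings in dimension $d$} if for each $s$ there are an $s'$ and a polynomial $p$
such that every integral $(d-1)$-cycle $z$ of scale at most $s$ bounds a real $d$-chain of scale at most $s'$ and mass at most $p(\|z\|)$.\\

\begin{lemma}\label{lem:qi} This property is a quasi-isometry invariant.
To verify it, we need only consider cycles $z$ whose vertices lie within distance $s\|z\|$ of the identity.
\end{lemma}
\begin{proof} Push a cycle forward by a quasi-isometry, fill it, and push the filling back by a quasi-inverse.
The boundary of the result differs from the original cycle by the boundary of a prism, whose scale is bounded and whose mass is linear.
For the second claim, split the cycle according to the connected components of its support and translate each piece.
\end{proof}

We write $\epsilon$ for the chain map induced by the constant map at a base point, and $\times$ for the shuffle product of chains.

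\begin{lemma}\label{lem:diagonal} Let $S$ have base point $u$, and let $\mu \colon S^{r} \rightarrow S'$ be a map.
Put $\mu_{0}(x)=\mu(x,\ldots,x)$ and $\mu_{a}(x)=\mu(u,\ldots,x,\ldots,u)$, with $x$ in position $a$.
Let $\Sigma$ be a set of simplices of $S$ of dimension at most $j$, where $j \geq 1$, that is closed under faces.
Suppose that $h$ is a chain homotopy from the inclusion $i$ to $\epsilon$ on the $(j-1)$-skeleton of $\Sigma$.
Then $\mu_{0}-\epsilon$ is chain homotopic on $\Sigma$ to $\sum_{a=1}^{r}(\mu_{a}-\epsilon)$.

The value of this homotopy on $\sigma$ is a sum of terms $\pm\mu(c)$, whose number is bounded in terms of $j$ and $r$.
Each $c$ is either a simplex with vertices in $\sigma^{r}$, or a product $c_{1} \times \cdots \times c_{r}$ in which each factor is $u$, $\tau$ or $h\tau$ for some face $\tau$ of $\sigma$.
\end{lemma}
\begin{proof} By the Eilenberg--Zilber theorem, $\mu_{0}$ is naturally homotopic to the composite of the Alexander--Whitney diagonal, $i^{\otimes r}$, the shuffle product and $\mu$.
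Extend $h$ by zero and put $\rho=i-\epsilon-\partial h-h\partial$.
This chain map vanishes below dimension $j$.
Using $h$, replace each factor $i$ by $\epsilon+\rho$, and expand.
A term with two factors $\rho$ vanishes below dimension $2j$, and so vanishes on $\Sigma$.
In each term with one factor $\rho$, use $h$ again to replace $\rho$ by $i-\epsilon$.
\end{proof}

\subsection{Circuits}

A dyadic map $\theta$ has {\em size} at most $m$ if the following holds for some $L \leq m$.
On each cylinder $\lambda_{w}X$ of depth $L$, each of $\theta$ and $\theta^{-1}$ is either undefined or of the form $\lambda_{w'}\lambda_{w}^{-1}$,
and there are Boolean circuits with at most $m$ gates, counting inputs and outputs, that decide from $w$ which case holds and compute $w'$, padded with blanks.
The size of a clopen set is that of its identity map.
A composite, or a disjoint union, of $k$ maps of size at most $m$ has size polynomial in $k$ and $m$.
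In particular, the size of an element of $G$ is at most polynomial in its word length.

The following convention is used throughout.
In a construction, a quantity is {\em bounded} if it has a bound depending only on $n$ and on the dimension and scale of the input.
It is {\em small} if it is at most a polynomial in the size of the input, the polynomial depending only on the same data.
An object is small if its size is small.

\section{Word length and circuit size}

In this section, $n \geq 2$.
We call an element of $G$ {\em short} if its word length is small, and we prove that small elements are short.

\begin{lemma}\label{lem:clopen} Every non-empty small clopen set $E$ is the image of a small brick.
\end{lemma}
\begin{proof} Write $\cong$ for a bijection made of small dyadic maps.
Deleting a cell that is too deep to affect membership of $E$ gives $E \cong E \sqcup E$.
Thus $E \sqcup X \cong E \sqcup E \sqcup (X \setminus E) \cong X$, and this holds for every small clopen set.
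Now $E$ is the disjoint union of a small cylinder and a small set $E'$, and so $E \cong X \sqcup E' \cong X$.
\end{proof}

\begin{lemma}\label{lem:bennett} Every small $h \in G$ agrees on $\lambda_{0}X$ with a short element.
\end{lemma}
\begin{proof} Moving the top cell of one stack to another is a fixed element of $G$, and so is exchanging the top two cells of a stack.
Hence any redistribution of the top $M$ cells of the stacks has word length polynomial in $M$.
The same is then true of any fixed operation applied to boundedly many of these cells.
We need the reversible gates NOT, controlled-NOT and Toffoli, and the insertion or deletion of a cell containing $0$, possibly under the control of another cell.
These last operations are not bijections of $X$.
But if we perform them beneath a leading $0$, then they map a subset of $\lambda_{0}X$ into $\lambda_{0}X$, and so they extend to fixed elements of $G$.

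The set $h\lambda_{0}X$ misses a small cylinder.
By redistributing and flipping cells we carry this cylinder to some $\lambda_{1^{k}}X$,
and a power of an element extending $11x \mapsto 1x$ carries that to $\lambda_{1}X$.
We may therefore assume that $h\lambda_{0}=\lambda_{0}b$ for a small brick $b$.
Let $b(wx)=w'x$ on the cylinders of depth $L$, and let $c$ record, in unary, the differences between the lengths in $w'$ and $w$.
Since $b$ and $b^{-1}$ are small, there are small circuits that compute $(w',c)$ from $w$, compute $w$ from $(w',c)$, and compute $c$ from the top cells of $w'x$.
Given enough zeros as workspace, we can run such a circuit with reversible gates, add its output modulo $2$ to chosen cells, and run it backwards.

Now proceed as follows, beneath the leading $0$.
Insert the workspace, and write $w'$ and $c$ in it.
Use them to turn $w$ into zeros.
Insert or delete zeros, under the control of the digits of $c$, until their numbers are the lengths in $w'$, and exchange these zeros with $w'$.
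Erase $c$ by computing it again, and delete the workspace.
\end{proof}

\begin{proposition}\label{prop:short} Every small element of $G$ is short.
\end{proposition}
\begin{proof} First let $\tau$ be a small involution, given by $w \mapsto w'$ on the cylinders of depth $L$.
Let $E$ be the union of those cylinders for which the vector of length differences is lexicographically positive, or for which it is zero and $w$ precedes $w'$.
Then $\tau$ exchanges the disjoint small sets $E$ and $\tau E$ and fixes all other points.
Cutting $E$ in two, we may assume that $E \cup \tau E \neq X$.
By Lemma~\ref{lem:clopen}, $\tau=hth^{-1}$ for some small $h$, where $t$ is the fixed element exchanging $00x$ and $01x$.
This conjugate depends only on the restriction of $h$ to $\lambda_{0}X$, and so $\tau$ is short by Lemma~\ref{lem:bennett}.

For small $g$ and $g'$, write $g \equiv g'$ if $g^{-1}g'$ is a product of boundedly many small involutions.
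This relation respects products, and it remains to prove that $g \equiv 1$.
Let $g_{w}$ be $\lambda_{w}g\lambda_{w}^{-1}$, extended by the identity.
Let $\rho$ bring the cell at depth $M$ of the first stack to the top, where $M$ is small but much larger than the size of $g$.
The map $g$ moves this cell to a depth $M+c$, where $c$ can be computed from shallower cells of the image.
Let $\rho'$ return it to depth $M$ by cyclically permuting the cells in between.
Then $\rho\rho'g\rho^{-1}=g_{0}g_{1}$.
A cyclic permutation is a product of two reversals, so each of $\rho$ and $\rho'$ is a product of two small involutions.
Hence $g \equiv g_{0}g_{1} \equiv g_{0}^{2}$.
Applying this to $g_{0}$ gives $g_{0} \equiv g_{00}^{2} \equiv g_{0}^{2}$,
because $g_{00}$ and $g_{0}$ are conjugate by a fixed element of $V$, and $V$ is generated by involutions.
Thus $g_{0} \equiv 1$, and so $g \equiv 1$.
\end{proof}

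\section{Constructing complexes from packets}

\subsection{Packets, charts and frames}

A packet is a way of handling exponentially many bricks as a single object.\\

\noindent
{\bf Definition. }A {\em packet} is a map $P \colon \{0,1\}^{A} \times X \rightarrow X$, with $A$ finite,
such that $\lambda_{y}x \mapsto P(y,x)$ is a brick for some, and hence any, ordering of $A$.
The set $A$ is the {\em pool}, and we identify packets that differ by renaming it.
A {\em chart} is a finite set of packets with disjoint images. It is {\em plain} if all its pools are empty, so that it is a set of bricks.\\

For each packet we choose, once and for all, an ordering of the pool for which the above brick has least size, and we call this brick the {\em default} of the packet.
The {\em size} $|\varphi|$ of a chart is $2$ plus the sum of the cardinalities of its pools and the sizes of its defaults.
We write $\im \varphi$ for the union of the images of its packets.
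Dyadic maps act on charts, where defined, by composition on the left.

The {\em coordinates} of $P$ are its pool bits and its stack cells, regarded as functions on $\im P$.
A {\em subpacket} of $P$ is a packet obtained by fixing the values of some pool bits and of a finite initial segment of each stack.
Write $\psi \leq \varphi$ if each packet of $\psi$ is a subpacket of a packet of $\varphi$.
Write $\psi \leq_{s} \varphi$ if, in addition, each $P \in \varphi$ has a set of at most $s$ coordinates that contains every coordinate fixed by any of its subpackets in $\psi$.
When $s$ is bounded, we say that $\psi$ is {\em boundedly below} $\varphi$; in this case $\psi$ is small if $\varphi$ is.
To {\em split} a packet on a set of coordinates is to replace it by all the subpackets that fix exactly those coordinates.

Let $o \in X$ be the point whose cells are all $0$, and put $u=\lambda_{1}$ and $U=uX$.
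We use two classes of charts:
$$\cF=\{\varphi \colon \im\varphi=X\} \quad\text{and}\quad \cU=\{\varphi \colon U \subseteq \im\varphi \text{ and } o \notin \im\varphi\}.$$
The elements of $\cF$ are called {\em frames}.
The plain charts form classes $\cF^{0}$ and $\cU^{0}$, with base points $\{1\}$ and $\{u\}$.
Two charts in one of these classes are {\em $s$-close} if some $\chi$ in that class is $\leq_{s}$ both of them.
They are {\em close} if this holds with $s$ bounded.

\begin{lemma}\label{lem:meets} The relations `boundedly below' and `close' are transitive, at the cost of increasing the bound.
Given boundedly many mutually close charts, some chart of the class is boundedly below them all.
\end{lemma}
\begin{proof} If $\chi \leq_{s} \psi \leq_{s} \varphi$ then $\chi \leq_{s+2^{s}s} \varphi$.
If $\psi,\psi' \leq_{s} \varphi$, then the non-empty intersections of a packet of $\psi$ with a packet of $\psi'$ form a chart of the class that is $\leq_{s}$ both.
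The claims follow by repeating these two observations.
\end{proof}

A chain of charts has {\em scale} at most $s$ if any two vertices of any one of its simplices are $s$-close.
The size of a simplex, or of a chain, is the largest size of a vertex.
For $c=\sum c_{\sigma}\sigma$ and $a \geq 0$, put $\|c\|_{a}=\sum |c_{\sigma}|\,|\sigma|^{a}$.
A linear map, defined on the chains of a given scale and dimension, is {\em controlled} if it takes each simplex to an integral chain of bounded scale, small mass and small size.
For such a map $f$ and each $a$, there are $b$ and $K$ with $\|fc\|_{a} \leq K\|c\|_{b}$.

We identify $g \in G$ with the frame $\{g\}$.
Two elements of $G$ are close precisely when their distance is bounded, since either condition confines $g^{-1}g'$ to a finite set.

\begin{lemma}\label{lem:path} Let $n \geq 2$.
Two small plain charts with the same non-empty image are joined by a path of plain charts with that image which has bounded scale, small length and small size.
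\end{lemma}
\begin{proof} Merging two bricks at a time, we join the charts to single small bricks $b$ and $b'$.
By Proposition~\ref{prop:short}, $b^{-1}b'$ is represented by a word of small length.
Multiply $b$ by the prefixes of this word.
\end{proof}

\subsection{Thin simplices}

Close charts may differ in many packets at once.
We now show that it is enough to change a few packets at a time.
A simplex $(\varphi_{0},\ldots,\varphi_{p})$ is {\em $s$-thin} if $\varphi_{k} \leq_{s} \varphi_{i}$ for $i<k$,
and all but at most $s$ of the packets of each vertex are common to all the vertices.
It is {\em thin} if this holds with $s$ bounded.

\begin{lemma}\label{lem:thin} In each of our classes, there is a controlled chain map $\beta$, defined on the chains of scale at most $s$ up to any given dimension, with the following properties.
\begin{enumerate}
\item The simplices of $\beta\sigma$ are thin, and each of their vertices is boundedly below a vertex of $\sigma$.
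\item If $\sigma$ is $s$-thin then $\beta\sigma=\sigma$.
\item There is a controlled homotopy from $\beta$ to the identity.
\end{enumerate}
\end{lemma}
\begin{proof} For each vertex set $T$ of a simplex, choose a chart $\chi_{T}$ that is boundedly below $\chi_{T'}$ for all non-empty $T' \subset T$.
This is possible by Lemma~\ref{lem:meets} and induction.
If $T$ is the vertex set of an $s$-thin simplex, take $\chi_{T}$ to be its least element.
Barycentric subdivision, with $\chi_{T}$ as the barycentre of $T$, replaces each simplex by boundedly many descending ones.
It fixes an $s$-thin simplex, because all but one of the terms are degenerate.

Now let $\sigma=(\varphi_{0} \geq \cdots \geq \varphi_{p})$ be one of these descending simplices.
We construct, by induction on $p$, a thin chain $\beta'\sigma$ with boundary $\beta'\partial\sigma$ whose vertices are boundedly below $\varphi_{0}$.
If $\sigma$ is $s$-thin, put $\beta'\sigma=\sigma$.
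Otherwise, list the packets $P_{1},\ldots,P_{k}$ of $\varphi_{0}$.
For $\psi \leq \varphi_{0}$, obtain $H_{t}\psi$ from $\psi$ by removing the subpackets of $P_{1},\ldots,P_{t}$ and inserting $P_{1},\ldots,P_{t}$ themselves.
The maps $H_{t}$ preserve order, $H_{0}$ is the identity, $H_{k}$ is constant, and $H_{t}\psi \leq H_{t+1}\psi$ with equality outside $P_{t+1}$.
The prisms between consecutive maps therefore fill $\beta'\partial\sigma$ by a thin chain of small mass and size.

Let $\beta$ be the subdivision followed by $\beta'$.
The homotopy in (3) is built by induction on dimension, by coning to a vertex of $\sigma$; its scale is bounded by (1).
\end{proof}

\section{Emptying the pools}

\subsection{Yards}

A {\em yard} consists of a finite set $I$ of {\em items}, divided into at most $r$ classes, together with $d$ stacks for each class.
An {\em arrangement} places some of the items, in order, on stacks of their own class.
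The other items form its pool, and their number is its {\em height}.
Put $t' \leq t$ if $t'$ is obtained from $t$ by moving items from the tops of the stacks to the pool.
Chains in this poset are understood to be integral and to consist of descending simplices.

\begin{lemma}\label{lem:yard} Given $r$, $d$ and $s$, there are $s'$ and $k$ such that, in any such yard,
every cycle $z$ of dimension at most $d-2$ and height at most $s$ bounds a chain of height at most $s'$ and mass at most $(|I|+2)^{k}\|z\|$.
\end{lemma}
\begin{proof} In this proof, `bounded' means bounded in terms of $r$ and $d$, independently of a large constant $K$ that is chosen last.
Put $R=rd$. For $h \geq K$, put $\delta=\lfloor h/K \rfloor$ and $h_{q}=h-R^{d-1-q}\delta$, where $0 \leq q \leq d-1$.
We require $K$ to be so large that $h_{0} \geq h/2$.
We shall construct a chain map $\rho$ on the simplices of height at most $h$ and dimension at most $d-1$ with the following property:
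if $\sigma$ is a $q$-simplex with least vertex $t$, then $\rho\sigma$ has bounded mass and its vertices lie above $t$ and have height at most $h_{q}$.
Moreover, $\rho\sigma=\sigma$ if $t$ has height at most $h_{0}$.

This suffices.
Cone $z$ to the least arrangement, and apply these maps for smaller and smaller $h$ until $h<\max(K,2s)$.
There are $O(\log(|I|+2))$ steps. Each multiplies the mass by at most a constant, and none changes $z$.

If $t$ is a vertex of height greater than $h_{0}$, obtain $\rho t$ by placing enough items on the stacks.
Now let $q \geq 1$, suppose that $t$ has height greater than $h_{0}$, and put $y=\rho\partial\sigma$.
If $t$ has height at most $h_{q}$, cone $y$ to $t$.
Otherwise, let the height of $t$ be $h_{q}+\ell$, so that $1 \leq \ell \leq R^{d-1-q}\delta$.
Since $h_{q}-h_{q-1} \geq (R-1)\ell$, each vertex $x$ of $y$ is obtained from $t$ by placing at least $R\ell$ items.
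Thus some stack receives at least $\ell$ of them.
Obtain $\bar{x}$ from $t$ by placing only the first $\ell$ items on each such stack, and nothing on the other stacks.
The map $x \mapsto \bar{x}$ preserves order, $\bar{x} \leq x$, and $\bar{x}$ has height at most $h_{q}$.
After adding a prism, it remains to fill $\bar{y}$.

A {\em block} is a stack together with a word of $\ell$ distinct items of its class from the pool of $t$.
Let $\mathcal{K}$ be the simplicial complex whose simplices are the sets of blocks with distinct stacks and disjoint items.
Each non-empty simplex describes an arrangement above $t$ of height at most $h_{q}$, and $\bar{y}$ is a cycle in the barycentric subdivision of $\mathcal{K}$.
Some class has at least $h/2r$ items in the pool of $t$; let $J$ be its set of stacks.
For $J' \subseteq J$ and a bounded set $B$ of blocks, let $\mathcal{K}(J',B)$ be spanned by the blocks that use no stack in $J \setminus J'$ and no item of $B$.

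We claim that, in the augmented chain complex of $\mathcal{K}(J',B)$, a cycle $w$ of dimension at most $|J'|-2$ with boundedly many vertices bounds a chain with boundedly many vertices.
There is nothing to prove if $J'$ is empty.
Otherwise, choose $i \in J'$ and write $w=w'+\sum_{v} v \cdot w_{v}$, where $v$ runs over blocks on stack $i$, the dot denotes the cone, and $w'$ and the $w_{v}$ avoid stack $i$.
By induction, $w_{v}=\partial c_{v}$ in $\mathcal{K}(J' \setminus \{i\},B \cup \{v\})$.
The cycle $w+\sum_{v}\partial(v \cdot c_{v})$ avoids stack $i$, and we cone it to a block on stack $i$ made of unused items.
Such a block exists when $K$ is large, because only boundedly many blocks have been used and $\ell \leq R^{d}h/K$.
This proves the claim.

Taking $J'=J$ and $B=\varnothing$, we see that $\bar{y}$ bounds in the subdivision of a subcomplex with boundedly many vertices.
There are only finitely many such configurations up to isomorphism, so the filling may be chosen with bounded mass.
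\end{proof}

We shall need to choose arrangements coherently over a complex of thin simplices.
Suppose that we are given the following.
\begin{itemize}
\item For each simplex $\tau$, a poset $Y(\tau)$ with a height function.
\item For each face $\tau'$ of $\tau$, an order-preserving {\em restriction} $Y(\tau) \rightarrow Y(\tau')$. Restrictions are transitive and take bounded heights to bounded heights.
\item For $\tau \subseteq \sigma$, a subposet $Y_{\sigma}(\tau)$ of $Y(\tau)$. These increase with $\sigma$ and are preserved by restriction.
Each is the poset of a yard with boundedly many classes, $d$ stacks for each class and a small number of items, with heights shifted by a bounded amount.
\end{itemize}
Let $E$ be the total complex of $\bigoplus_{\tau}\tau \otimes C_{\ast}(Y(\tau))$, and let $E_{\sigma}$ be its subcomplex $\bigoplus_{\tau \subseteq \sigma}\tau \otimes C_{\ast}(Y_{\sigma}(\tau))$.
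Summing the coefficients of $0$-chains gives a chain map from $E$ to the chains of the original complex, which we call the {\em projection}.

\begin{lemma}\label{lem:lift} In dimensions at most $d-1$, there is a chain map $\Lambda$ such that $\Lambda\sigma$ lies in $E_{\sigma}$, projects to $\sigma$, and has bounded height and small mass.
\end{lemma}
\begin{proof} We use induction on dimension.
Choose $t \in Y_{\sigma}(\sigma)$ of bounded height.
Then $\zeta=\Lambda\partial\sigma-\partial(\sigma \otimes t)$ is a cycle in $E_{\sigma}$ that projects to zero.
Its terms $\tau \otimes y_{\tau}$ with $\dim\tau$ maximal involve cycles $y_{\tau}$ of dimension at most $d-2$.
Fill these by Lemma~\ref{lem:yard} and subtract the corresponding boundaries; this lowers the maximal value of $\dim\tau$.
After boundedly many steps we have $\zeta=\partial\xi$, where $\xi$ projects to zero.
Put $\Lambda\sigma=\sigma \otimes t+\xi$.
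\end{proof}

Suppose, finally, that a point $v(\varphi,t)$ of some set is given for each vertex $\varphi$ and each $t \in Y(\varphi)$.
We send $(\varphi_{0},\ldots,\varphi_{p}) \otimes (t_{0},\ldots,t_{q})$ to the shuffle triangulation of the grid of points $v(\varphi_{i},t_{k}|_{\varphi_{i}})$.
This defines a chain map on $E$, which we also call $v$.

\subsection{From charts to plain charts}

\begin{proposition}\label{prop:gamma} For each scale, there is a controlled chain map $\gamma$ from $\cF$ to $\cF^{0}$, defined in dimensions at most $n-1$.
On plain chains, there is a controlled homotopy in $\cF^{0}$ from $\gamma$ to the identity.
The same holds for $\cU$ and $\cU^{0}$.
\end{proposition}
\begin{proof} An {\em arrangement} of a packet is a packet obtained from it by redistributing finitely many of its coordinates among the pool and the $n$ stacks.
The default is an example.
An arrangement of a chart is a choice of one for each of its packets.
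Its height is the total cardinality of the pools, and the order is as in a yard.

Let $\sigma$ be thin, with greatest vertex $\varphi_{0}$.
A coordinate of a packet of $\varphi_{0}$ is {\em $\sigma$-active} if it is fixed in some subpacket that occurs in $\sigma$.
There are boundedly many such coordinates.
Let $Y(\sigma)$ consist of the arrangements of $\varphi_{0}$ whose pools contain all the $\sigma$-active coordinates.
Such an arrangement restricts to each subpacket occurring in $\sigma$: delete the fixed coordinates from the pool.
This defines the restriction maps.

If $Q$ is a packet occurring in $\sigma$, call a coordinate of $Q$ {\em loose} if it lies in the pool of $Q$ or comes from a $\sigma$-active coordinate.
Let $Y_{\sigma}(\tau)$ consist of those elements of $Y(\tau)$ that are the default on each packet common to all vertices of $\sigma$,
and that move only loose coordinates of the other packets, keeping them in the pool or above all the remaining cells.
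This is the poset of a yard with $d=n$.
Its classes correspond to the boundedly many other packets, and its items are their loose coordinates that are not $\tau$-active.
These posets increase with $\sigma$ and are preserved by restriction, and so Lemma~\ref{lem:lift} applies.

Let $v(\varphi,t)$ be the plain chart obtained by splitting each packet of $t$ on its whole pool.
It has the same image as $\varphi$.
For the arrangements in $\Lambda\sigma$ it is small, because the pools are bounded and only a small number of coordinates have been moved.
In each grid, later points are boundedly below earlier ones.
Thus $\gamma=v\Lambda\beta$ is controlled.
If $\sigma$ is plain, then each thin simplex in $\beta\sigma$ has only boundedly many loose coordinates, and so all vertices of $\gamma\sigma$ are close to those of $\sigma$.
Coning gives the homotopy.
\end{proof}

\subsection{From plain frames to the group}

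Here $n \geq 1$ is arbitrary, and there is no restriction on the dimension, because we can build as many stacks of bricks as we like.

\begin{proposition}\label{prop:pi} For each scale, and up to any given dimension, there is a controlled chain map $\pi$ from $\cF^{0}$ to $G$.
On the chains of $G$, there is a controlled homotopy in $G$ from $\pi$ to the identity.
\end{proposition}
\begin{proof} Choose $d$ larger than the given dimension.
For thin $\tau$, let $Y(\tau)$ consist of the arrangements on $d$ stacks of the bricks of its greatest vertex in which every stacked brick is common to all the vertices of $\tau$.
Restriction keeps the stacks and puts all other bricks in the pool.
Put $Y_{\sigma}(\tau)=Y(\tau)$ and apply Lemma~\ref{lem:lift}.

Given an arrangement $t$ of $\varphi$, replace each non-empty stack $b_{1},\ldots,b_{l}$, read from the top, by the brick $b_{1} \ast (b_{2} \ast (\cdots \ast b_{l}))$.
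At bounded height, this gives a frame with boundedly many bricks, and in each grid later frames are boundedly below earlier ones.
Merge these bricks in any order to get $v(\varphi,t) \in G$, which is close to that frame.
Then $\pi=v\Lambda\beta$ is controlled.
If $\sigma$ lies in $G$, then the frames in $\beta\sigma$ have boundedly many bricks, so all vertices of $\pi\sigma$ are close to those of $\sigma$, and we cone as before.
\end{proof}

The following is due to Weis \cite{Weis}. We include a proof because it is now short.

\begin{corollary}\label{cor:V} The group $V$ has polynomial fillings in every dimension.
\end{corollary}
\begin{proof} Let $z$ be a cycle of mass $N$ as in Lemma~\ref{lem:qi}.
Each of its vertices is a union of $O(N)$ prefix replacements.
So there is a frame $Q$, consisting of $O(N^{2})$ standard bricks, that lies below every vertex $g$.
Obtain $g_{t}$ from $\{g\}$ by $t$ rounds of halving every brick that is not yet in $Q$.
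If $g$ and $g'$ are close and $|t-t'| \leq 1$, then $g_{t}$ and $g'_{t'}$ are close, and $g_{t}=Q$ once $t$ exceeds the number of bricks in $Q$.
The prisms therefore fill $z$ in $\cF^{0}$ with polynomial mass and size.
Now apply Proposition~\ref{prop:pi}.
\end{proof}

\section{Charts have an idempotent product}

From now on, $n \geq 2$.
The goal of this section is to fill cycles in $\cU^{0}$.
The advantage of $\cU$ over $\cF$ is that its charts leave room in $X$, and we use this room to hold products.

\subsection{The product}

Let $r$ be $2$ or $3$.
A point of $X^{[r]}$ is a tuple $(x^{1},\ldots,x^{r})$ of points of $X$ together with an {\em alignment}:
for each $i$, the $i$th stacks are written along $\mathbb{Z}$, from starting positions given up to a common translation, so that they agree at all sufficiently large positions.
Thus $X^{[2]}$ is the groupoid of the higher rank graph $C$.
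A dyadic map acts, where it is defined, on any one entry by replacing prefixes and leaving the other cells at their positions.
Write $\Delta x$ for $(x,\ldots,x)$ with equal starting positions.

Identify two cells at position $q$ in the $i$th stacks of $x^{a}$ and $x^{b}$ if these stacks agree at all positions from $q$ onwards.
We call the resulting classes {\em nodes}.
Each node has a successor at the next position, and a node is {\em forked} if another node has the same successor; the two then carry different values.
The {\em pattern} of a point consists of the starting positions, the identifications and the values at the forked nodes.
Any assignment of values to the unforked nodes gives a point with the same pattern, since the forked nodes prevent further identifications.
So the points with a given pattern form a copy of $\{0,1\}^{A} \times X$.
Its stacks consist of the nodes shared by all $r$ entries, and its pool $A$ consists of the other unforked nodes.
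The {\em span} of a pattern is the largest distance from a starting position to the first node in that direction shared by all the entries.
The number of patterns of span at most $L$ is polynomial in $L$.

Define an injection $\eta \colon X^{[r]} \rightarrow X \setminus \{o\}$ as follows.
Put $\eta\Delta x=x$ for $x \in U$, and $\eta\Delta\lambda_{0}x=\lambda_{01}x$.
List the patterns other than $\Delta X$ by increasing span, and map them onto $\lambda_{001}X, \lambda_{0001}X,\ldots$ in turn, by writing the pool on the first stack and then adding the prefix.

Given packets $P^{1},\ldots,P^{r}$, each pattern yields a packet
$$(y^{1},\ldots,y^{r},\xi) \mapsto \eta\big(P^{1}(y^{1},\xi^{1}),\ldots,P^{r}(y^{r},\xi^{r})\big),$$
where $\xi$ runs over the points with that pattern.
Its pool is the disjoint union of the pools of the $P^{a}$ and the pool of the pattern.\\

\noindent
{\bf Definition. }For $\varphi^{1},\ldots,\varphi^{r} \in \cU$, the {\em product} $\mu(\varphi^{1},\ldots,\varphi^{r})$ is the set of those packets of the above form, with $P^{a} \in \varphi^{a}$, whose images meet $U$.\\

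\begin{lemma}\label{lem:product} The product belongs to $\cU$ and is small.
If the factors are replaced by close charts, then the product is replaced by a close chart.
\end{lemma}
\begin{proof} The packets have disjoint images, omit $o$ and cover $U$.
Let the factors have size at most $m$.
If a packet meets $U$, then its pattern contains a point obtained from some $\Delta x$ by replacing prefixes of length at most $m$, and so has span $O(m)$.
There is only a small number of such packets.
To evaluate one of them, we write out the top cells of the $r$ entries, apply the circuits for the $P^{a}$, and look up the new pattern, whose span is again $O(m)$.
The inverse is evaluated in the same way.
Thus the product is small.

For the last claim, it is enough by Lemma~\ref{lem:meets} to replace one factor, say $\varphi^{1}$, by a chart $\psi \leq_{s} \varphi^{1}$.
Let $Q \in \psi$ be a subpacket of $P \in \varphi^{1}$, and consider a point in a packet of the new product that is built from $Q$.
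We can describe this point using either $P$ or $Q$ in the first entry.
Suppose that, in direction $i$, the first entry starts at position $p$ when we use $P$.
When we use $Q$, it starts in the window $[p,p+s]$ and is otherwise unchanged.
Outside these windows, the two descriptions have the same nodes, the same forked nodes and the same nodes shared by all entries.
In each description, fix the values of all the nodes in the windows, and of the pool bits of $P$ that are fixed anywhere in $\psi$.
This fixes boundedly many coordinates, and those in the stacks form initial segments, because a node shared by all entries has position at least $p$.
The two subpackets so obtained have the same points and the same coordinates, and so they are equal.
Those subpackets of this kind that meet $U$ form a chart in $\cU$ that is boundedly below both products.
\end{proof}

\subsection{Filling cycles of charts}

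\begin{proposition}\label{prop:eckmann} Let $\Sigma$ consist of the simplices of $\cU^{0}$ with dimension at most $j$, scale at most $s$ and size at most $m$.
Then the inclusion $i$ of $\Sigma$ in $\cU$ is chain homotopic to $\epsilon$ by a homotopy whose values are integral, of bounded scale, and of mass and size polynomial in $m$.
\end{proposition}
\begin{proof} Write $[f]$ for the class of $f-\epsilon$ modulo homotopies of this kind; these classes lie in an abelian group.
We prove that $[i]=0$ by induction on $j$.
All vertices of $\Sigma$ have their images in the complement $S_{0}$ of the cylinder of depth $m$ around $o$.
By Lemma~\ref{lem:clopen}, we can add a small brick to any of them, and to $\{u\}$, so that the image becomes the complement of the cylinder of depth $m+1$ around $o$.
The case $j=0$ now follows from Lemma~\ref{lem:path}.

Let $j \geq 1$.
Put $\alpha(\varphi)=\mu(\varphi,\{u\})$.
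For a suitable small $M$, the images of these charts lie in the small clopen set $S$ of points $\eta(x,y)$ such that $y \in U$ and $(x,y)$ has span at most $M$.
Call a small dyadic map with domain $S_{0}$ or $S$ {\em admissible} if it fixes $U$ pointwise and its image omits $o$.
For $r=2,3$, we have the admissible maps
$$\theta_{0}(x)=\eta\Delta x \text{ on } S_{0} \quad\text{and}\quad \theta_{a}(\eta(x,y))=\eta(y,\ldots,x,\ldots,y) \text{ on } S,$$
where $1 \leq a \leq r$, the entry $x$ is in position $a$, and the copies of $y$ have equal starting positions.
If $\varphi$ is plain, then $\mu(\varphi,\ldots,\varphi)$ consists of the bricks of $\theta_{0}\varphi$ that meet $U$, and so is close to $\theta_{0}\varphi$.
The product with $\varphi$ in position $a$ and $\{u\}$ elsewhere is $\theta_{a}\alpha(\varphi)$, since repeating an entry does not change the nodes.
By the induction hypothesis, Lemma~\ref{lem:diagonal} and Lemma~\ref{lem:product}, we obtain
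\begin{equation}\label{eq:sum}
[\theta_{0}i]=[\theta_{1}\alpha]+\cdots+[\theta_{r}\alpha] \qquad (r=2,3).
\end{equation}

We claim that the classes $[\theta i]$ and $[\theta\alpha]$ do not depend on the admissible map $\theta$.
Take $r=3$.
Then the images of $\theta_{0},\theta_{1},\theta_{2},\theta_{3}$ are pairwise disjoint outside $U$.
Let $\theta$ be admissible on $S$.
Near $o$, choose two disjoint small cylinders that miss $o$ and the images of these five maps.
Let $\theta'$ and $\theta''$ be admissible maps that send $S \setminus U$ into the first and the second cylinder, respectively.
Any small element of $G$ that fixes $U$ and $o$ pointwise acts on our classes.
The involution that exchanges $\theta_{1}x$ and $\theta'x$ for $x \in S \setminus U$ is such an element, and it fixes three of the four terms in (\ref{eq:sum}).
It follows that $[\theta_{1}\alpha]=[\theta'\alpha]$.
Apply to this equation the similar involution for $\theta_{1}$ and $\theta''$, and then the one for $\theta''$ and $\theta$.
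Both fix the image of $\theta'$, and so $[\theta\alpha]=[\theta'\alpha]=[\theta_{1}\alpha]$.
The same argument, with $\theta_{0}$ in place of $\theta_{1}$, deals with $[\theta i]$.

The two cases of (\ref{eq:sum}) now read $[i]=2[\alpha]$ and $[i]=3[\alpha]$.
Hence $[\alpha]=0$ and $[i]=0$.
\end{proof}

\begin{corollary}\label{cor:charts} For each $s$, there is a controlled map $h$, from the $s$-thin chains of $\cU^{0}$ of dimension at most $n-2$ to thin chains of $\cU^{0}$, such that $\partial hz=z$ for every cycle $z$.
\end{corollary}
\begin{proof} A thin integral cycle of small mass and size bounds a chain of small mass and size in $\cU$, by Proposition~\ref{prop:eckmann}.
If the cycle has dimension at most $n-2$, then Proposition~\ref{prop:gamma} makes the filling plain, and Lemma~\ref{lem:thin} makes it thin without changing its boundary.
Now define $h\sigma$ inductively as such a filling of $\sigma-\epsilon\sigma-h\partial\sigma$.
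\end{proof}

\section{Our group has polynomial fillings below its rank}

We shall prove the following statement for $0 \leq j \leq n-2$.\\

\noindent
{\bf Condition $(\mathrm{P}_{j})$. }For each $s$ there is an $s'$ with this property.
For each $a$, there are $b$ and $K$ such that every real $j$-cycle $z$ in $\cF^{0}$ of scale at most $s$
bounds a chain $c$ in $\cF^{0}$ of scale at most $s'$ with $\|c\|_{a} \leq K\|z\|_{b}$.\\

Lemma~\ref{lem:path} gives $(\mathrm{P}_{0})$.
Let $1 \leq j \leq n-2$, assume $(\mathrm{P}_{q})$ for all $q<j$, and let $z$ be a $j$-cycle in $\cF^{0}$.
A chain constructed from $z$ is {\em cheap} if, for any prescribed $a$, the construction can be made to satisfy a bound $\|\cdot\|_{a} \leq K\|z\|_{b}$, with a bound on the scale that does not depend on $a$.
Controlled maps preserve cheapness.
Boundedly many cheap constructions can be composed: the scales are determined from the first step onwards, and the exponents are then chosen from the last step backwards.
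For cheap cycles, we write $y \sim y'$ if $y-y'$ bounds a cheap chain.

For a frame $f$, put
$$\iota_{0}f=\lambda_{0}f \cup \{\lambda_{1}\}, \qquad \iota_{1}f=\{\lambda_{0}\} \cup \lambda_{1}f, \qquad \Phi f=\lambda_{0}f \cup \lambda_{1}f.$$
The frames $\iota_{0}f$ are precisely those that contain $u$.

\subsection{Moving a cycle off $U$}

\begin{lemma}\label{lem:fibre} Let $\varphi \in \cU^{0}$, and let $y$ be a $q$-cycle in $\cF^{0}$ such that $\varphi$ is boundedly below all its vertices.
\begin{enumerate}
\item If $q<j$, then $y$ bounds a cheap chain with the same property.
\item There is a cheap cycle $y'$ with $y \sim \iota_{0}y'$.
\end{enumerate}
Here cheapness is relative to $y$, with bounds independent of $\varphi$.
\end{lemma}
\begin{proof} The size of $\varphi$ is at most polynomial in the size of any vertex $f$ of $y$, so polynomial factors in $|\varphi|$ do no harm.
Split each brick of $f$ on the coordinates fixed by $\varphi$, and replace the pieces inside $\im\varphi$ by $\varphi$ itself.
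This gives a frame that is boundedly below $f$ and contains $\varphi$.
It has the form $\varphi \cup \kappa f^{\ast}$, where $\kappa$ is a fixed small brick with image $X \setminus \im\varphi$, and $f^{\ast}$ is a small plain frame.
Close frames $f$ give close frames $f^{\ast}$.
A prism joins $y$ to $\varphi \cup \kappa y^{\ast}$.
For (1), fill $y^{\ast}$ using $(\mathrm{P}_{q})$.
For (2), use Lemmas~\ref{lem:clopen} and~\ref{lem:path} to join $\varphi$ to a small chart that has the same image and contains $u$, and take the prisms along this path.
\end{proof}

\begin{lemma}\label{lem:sharp} We have $z \sim z_{1}$ for a thin cycle $z_{1}$ such that, in each vertex of $z_{1}$, the brick whose image contains $o$ misses $U$.
\end{lemma}
\begin{proof} For a plain frame $f$, obtain $f^{t}$ by repeating $t$ times the following operation: split the brick at $o$ on the top cells of all its stacks.
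Let $\ell(f)$ be the least $t$ for which the brick at $o$ misses $U$. This number is small.
Suppose that $f' \leq_{s} f$.
The brick of $f'^{\,t}$ at $o$ lies between those of $f^{t}$ and $f^{t+s}$, and so $|\ell(f)-\ell(f')| \leq s$.
Moreover, at every point, the bricks of $f^{t}$ and $f'^{\,t}$ come from the same brick of $f$ by fixing initial segments whose lengths differ by a bounded amount.
So $f^{t}$ and $f'^{\,t}$ are close.
It follows that the prisms between the maps $f \mapsto f^{\min(t,\ell(f))}$, for $t=0,1,2,\ldots$, have bounded scale.
On each simplex they vanish after a small number of steps, and so their sum is a controlled homotopy.
Finally apply $\beta$, which only refines frames.
\end{proof}

\begin{proposition}\label{prop:move} There is a cheap cycle $z'$ with $z \sim \iota_{0}z'$.
\end{proposition}
\begin{proof} Replace $z$ by the cycle of Lemma~\ref{lem:sharp}.
For a vertex $f$, let $\hat{f} \in \cU^{0}$ be the set of bricks of $f$ that meet $U$.
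The map $f \mapsto \hat{f}$ takes thin simplices to thin simplices.
We work with sums of terms $\tau \otimes \sigma$, where $\tau$ is a simplex of $\cF^{0}$ of bounded scale, $\sigma$ is a thin simplex of $\cU^{0}$,
and every vertex of $\sigma$ is boundedly below every vertex of $\tau$.
Such a term is weighted by $|\tau|$.
The Alexander--Whitney formula
$$(f_{0},\ldots,f_{j}) \mapsto \sum_{k}(f_{0},\ldots,f_{k}) \otimes (\hat{f}_{k},\ldots,\hat{f}_{j})$$
takes $z$ to a cycle $\zeta$ of this kind, whose projections to the two factors are $z$ and $\hat{z}$.

By Corollary~\ref{cor:charts}, $\hat{z}$ bounds a cheap thin chain $\sum c_{\sigma}\sigma$.
By Lemma~\ref{lem:clopen}, the greatest vertex of each $\sigma$ is contained in a small plain frame $f_{\sigma}$.
Subtracting $\partial\sum c_{\sigma}f_{\sigma} \otimes \sigma$ from $\zeta$, we arrange that its second projection is zero.
Now write $\zeta=\sum y_{\sigma} \otimes \sigma$, and let $p$ be the largest dimension of a simplex $\sigma$ that occurs.
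For these simplices, $y_{\sigma}$ is a cycle of dimension $j-p$.
If $p \geq 1$, we fill it by Lemma~\ref{lem:fibre}(1), applied to the greatest vertex of $\sigma$, and subtract the corresponding boundary.
This lowers $p$.

After at most $j$ steps, we have $\zeta=\sum y_{\varphi} \otimes \varphi$, where the $y_{\varphi}$ are $j$-cycles.
We have subtracted only boundaries of cheap chains, and so the first projection gives $z \sim \sum y_{\varphi}$.
Now apply Lemma~\ref{lem:fibre}(2) to each term.
\end{proof}

\subsection{Doubling a cycle}

\begin{lemma}\label{lem:double} We have $\Phi z \sim 2z$.
\end{lemma}
\begin{proof} The elements $g \in V$ such that $gz \sim z$ for all $j$-cycles $z$, with bounds that may depend on $g$, form a normal subgroup.
If $g$ is supported in $U$, then $g\iota_{0}f$ is close to $\iota_{0}f$, and so $g$ belongs to this subgroup by Proposition~\ref{prop:move}.
Since $V$ is simple, the subgroup is all of $V$.
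Choose $g \in V$ with $g\lambda_{00}=\lambda_{0}$. Then $g\iota_{0}\iota_{0}f$ is close to $\iota_{0}f$, and so
$$\iota_{0}z \sim \iota_{0}\iota_{0}z' \sim g\iota_{0}\iota_{0}z' \sim \iota_{0}z' \sim z.$$
Exchanging the two halves of $X$ gives $\iota_{1}z \sim z$ as well.

The conditions $(\mathrm{P}_{q})$, for $q<j$, allow us to construct, one simplex at a time, a homotopy $h$ from the inclusion to $\epsilon$ in dimensions below $j$.
It has bounded scale, and for any prescribed $a$ we can arrange that $\|h\tau\|_{a}$ is polynomial in $|\tau|$.
Lemma~\ref{lem:diagonal}, applied to $(f,f') \mapsto \lambda_{0}f \cup \lambda_{1}f'$, now gives $\Phi z \sim \iota_{0}z+\iota_{1}z$.
\end{proof}

\begin{proposition}\label{prop:P} Condition $(\mathrm{P}_{j})$ holds.
\end{proposition}
\begin{proof} We show first that $z=\partial e$ for some chain $e$ of bounded scale, with no bound on its mass.
Split every brick of every vertex on the top $t$ cells of each stack, for $t=0,1,2,\ldots$, until all the bricks are standard.
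Then intersect with the cylinders of depth $t$, for $t=0,1,2,\ldots$, until all the frames coincide.
These operations keep close frames close, uniformly in $t$, and the prisms give $e$.

For a frame $f$, obtain $f^{[k]}$ by replacing each packet $P$ by $(y,y',x) \mapsto \lambda_{y}P(y',x)$, where $y \in \{0,1\}^{k}$ consists of $k$ new pool bits.
This operation preserves $\leq_{s}$, the size of $f^{[k]}$ is polynomial in $k$ and $|f|$, and $(f^{[1]})^{[k]}=f^{[k+1]}$.
Since $\Phi f \leq_{1} f^{[1]}$, Lemma~\ref{lem:double} gives a cheap chain $c$ in $\cF$ with $\partial c=2z-z^{[1]}$.
Hence $\partial c^{[k]}=2z^{[k]}-z^{[k+1]}$, and so for every $N$ the chain
$$c_{N}=\sum_{k=0}^{N-1}2^{-k-1}c^{[k]}+2^{-N}e^{[N]}$$
has boundary $z$.
Its scale is bounded independently of $N$.
Given $a$, there are $a'$ and $K$ such that $\|y^{[k]}\|_{a} \leq K(k+1)^{a'}\|y\|_{a'}$ for all chains $y$.
So the first sum is cheap, uniformly in $N$, and the weighted mass of the last term tends to zero.
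For large $N$, depending on $z$ and $a$, the chain $c_{N}$ is therefore cheap.
Its dimension is $j+1 \leq n-1$, and so Proposition~\ref{prop:gamma} turns it into a cheap filling of $z$ in $\cF^{0}$.
\end{proof}

This completes the induction.
Now let $z$ be an integral $j$-cycle in $G$ as in Lemma~\ref{lem:qi}, where $1 \leq j \leq n-2$.
Its size is polynomial in $\|z\|$, and hence so is each $\|z\|_{b}$.
Choose $a$ such that $\|\pi c\| \leq K\|c\|_{a}$ for chains of scale at most $s'$.
Filling $z$ by $(\mathrm{P}_{j})$ and applying Proposition~\ref{prop:pi}, we arrive at the upper bound.

\begin{theorem}\label{them:upper} The group $nV$ has polynomial fillings in each dimension $d$ with $2 \leq d \leq n-1$.
\end{theorem}

\begin{remark}{\em The case $d=2$ does not bound the ordinary Dehn function of $nV$ for $n \geq 3$, and it does not conflict with the $\mathsf{coNP}$-completeness of the word problem \cite{Birget2020}.
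A homological filling is not a certificate that a word is trivial, because to check that its edges cancel one must already be able to decide equality in the group.
Real coefficients were essential only in the last step of Proposition~\ref{prop:P} and in its inductive use; we do not know whether they can be avoided.}
\end{remark}

\section{A series of concrete cycles}

It remains to find cycles that are hard to fill.
Fix a point $\omega \in X$ none of whose stacks $\omega_{i}$ is eventually periodic, and let $\bar{\omega}_{i}$ be $\omega_{i}$ with its top cell flipped.
No sequence has both the form $w\omega_{i}$ and the form $w'\bar{\omega}_{i}$.
Fix $k \geq 2$.
For $y \in \{0,1\}^{k}$, define $\sgn_{y} \colon G \rightarrow \{\pm 1\}^{n}$ as follows:
the $i$th entry of $\sgn_{y}(g)$ is $+1$ precisely when the $i$th stack of $g^{-1}\lambda_{y}\omega$ has the form $w\omega_{i}$.
This map takes chains of $G$ to affine chains in the cube $[-1,1]^{n}$.

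\begin{lemma}\label{lem:winding} Let $z$ be an $(n-1)$-cycle in $G$.
Suppose that, for every $y \in \{0,1\}^{k}$, the cycle $\sgn_{y}(z)$ lies in the boundary of the cube and has degree $\pm 1$.
Then every real filling of $z$ of scale at most $s'$ has mass at least $2^{k}/K$, where $K$ depends only on $n$ and $s'$.
\end{lemma}
\begin{proof} Say that a simplex {\em serves} $y$ if no entry of $\sgn_{y}$ is constant on its vertices.
The image of a filling covers a generic interior point of the cube with total multiplicity $\pm 1$.
Thus, for each $y$, the simplices that serve $y$ carry mass at least $1$.

Suppose that $(g_{0},\ldots,g_{n})$ has diameter at most $s'$ and serves $y$.
The points $g_{l}^{-1}\lambda_{y}\omega$ differ by replacing prefixes of bounded length.
Such a replacement can destroy the suffix $\omega_{i}$ of $w\omega_{i}$ only if $w$ has bounded length.
Since this happens for every $i$, the point $g_{0}^{-1}\lambda_{y}\omega$ differs from $\omega$ by a replacement of prefixes of bounded length.
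There are boundedly many such points, and so each simplex serves boundedly many $y$.
Now sum over $y$.
\end{proof}

\begin{corollary}\label{cor:dehn} The Dehn function of $2V$ is at least exponential.
\end{corollary}
\begin{proof} Let $a_{i}$ flip the top cell of stack $i$, and let $b$ move the top cell of the first stack to the second.
The involutions $a_{2}$ and $b^{-k}a_{1}b^{k}$ flip different cells, and so they commute.
This gives a loop of length $4k+4$, along which the point $g^{-1}\lambda_{y}\omega$ is subjected to $a_{2}$, $b^{k}$, $a_{1}$, $b^{-k}$ in turn, twice over.
The powers of $b$ move only the word $y$, and leave the signs alone.
The signs therefore run through $(+,+)$, $(+,-)$, $(-,-)$, $(-,+)$ and back to $(+,+)$.
A van Kampen diagram gives a filling of bounded scale with mass linear in its area, and Lemma~\ref{lem:winding} applies.
\end{proof}

For general $n$, we put the word $y$ in a pool and let Section~5 build the cycle.

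\begin{theorem}\label{them:lower} Let $n \geq 2$.
There are integral $(n-1)$-cycles $z_{k}$ in $nV$, of uniformly bounded scale and of mass polynomial in $k$,
whose real fillings of any fixed scale have mass at least a positive constant times $2^{k}$.
In particular, $nV$ does not have polynomial fillings in dimension $n$.
\end{theorem}
\begin{proof} Let $P$ be the packet $(y,x) \mapsto \lambda_{y}x$ with $k$ pool bits.
For non-zero $\mathbf{e} \in \{-1,0,1\}^{n}$, define a frame $\varphi_{\mathbf{e}}$ as follows:
precompose $P$ with the flips of the top cells of those stacks $i$ with $e_{i}=-1$, and split on the top cells of those with $e_{i}=0$.
Replacing entries of $\mathbf{e}$ by $0$ lowers the frame.
The resulting descending simplices are thin, and the map $\varphi_{\mathbf{e}} \mapsto \mathbf{e}$ identifies them with the barycentric subdivision of the boundary of the cube.
Let $Z$ be their fundamental cycle.

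Take $\Lambda$ from the proof of Proposition~\ref{prop:gamma}.
The plain frames $v(\varphi,t)$ in that proof now have boundedly many bricks; merge the bricks of each to get an element $v'(\varphi,t)$ of $G$.
Then $z_{k}=v'\Lambda Z$ is an integral cycle of bounded scale whose mass is polynomial in $k$.

Let $\sigma$ be one of our simplices, with least vertex $\varphi_{\mathbf{e}}$, and suppose that $e_{i} \neq 0$.
No cell of stack $i$ is loose in $\sigma$, so the arrangements in $\Lambda\sigma$ can only place other coordinates on top of that stack.
Merging only adds a prefix.
Hence, for each vertex $g$ of $v'\Lambda\sigma$ and each $y$, the $i$th stack of $g^{-1}\lambda_{y}\omega$ has the form $w\omega_{i}$ if $e_{i}=1$, and the form $w\bar{\omega}_{i}$ if $e_{i}=-1$.
Thus $\sgn_{y}(v'\Lambda\sigma)$ lies in the face of the cube with centre $\mathbf{e}$.
These faces are convex, and they also carry the map $\varphi_{\mathbf{e}} \mapsto \mathbf{e}$.
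By the acyclic carrier theorem, $\sgn_{y}(z_{k})$ has degree $\pm 1$ in the boundary of the cube.
The result follows from Lemma~\ref{lem:winding}.
\end{proof}

We can now give the classification.

\begin{theorem}\label{them:main} Let $n,m \geq 1$. The groups $nV$ and $mV$ are quasi-isometric if and only if $n=m$.
\end{theorem}
\begin{proof} Let $n<m$.
If $n \geq 2$, then $mV$ has polynomial fillings in dimension $n$ by Theorem~\ref{them:upper}, and $nV$ does not by Theorem~\ref{them:lower}.
If $n=1$, then $V$ has polynomial fillings in dimension $m$ by Corollary~\ref{cor:V}, and $mV$ does not.
In both cases, Lemma~\ref{lem:qi} applies.
\end{proof}

Our arguments use the fact that the $n$ stacks can be operated independently, and so they do not apply as they stand to the other groups of \cite{LSV}.
Nevertheless, they suggest the following.

\begin{conjecture}{\em Let $C$ and $C'$ be strongly connected, aperiodic, row finite higher rank graphs with finitely many identities and no sources.
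If $\mathscr{G}(C)$ and $\mathscr{G}(C')$ are finitely generated and quasi-isometric, then $C$ and $C'$ have the same rank.}
\end{conjecture}

\end{document}
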